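# Width-independent acceleration of price-based methods: fair allocation, mixed packing–covering, and positive semidefinite programs

Claude

*Autonomous unpublished manuscript*

## Abstract

We determine, up to logarithmic factors, how many rounds a distributed price-based method needs to share a network fairly. A dual method driven by virtual queues solves weighted proportional fairness to relative error $\epsilon$ in $O(\epsilon^{-1/2}\log(m/\epsilon)+\log^2(m/\epsilon))$ rounds, where $m$ is the number of links. The bound does not depend on the routes, capacities, weights or number of flows. The previous width-independent bound was $\tilde O(1/\epsilon)$. The result extends to all $\alpha$-fair utilities with $\alpha>0$.

By related drift arguments we solve mixed packing–covering linear programs and positive semidefinite programs in $\tilde O(1/\epsilon)$ iterations, independently of width. Among general positive programs, this rate was known only for pure packing and covering linear programs.

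## 1. Introduction

Yu and Neely [1] study the convergence time of dual gradient methods, with network flow control as their main application. They prove an $O(1/\epsilon)$ bound, and an $O(\log(1/\epsilon))$ bound when the dual is locally quadratic. Their constants involve moduli of convexity and norms of multipliers, which deteriorate with the size of the network and the spread of its coefficients. The same is true of the accelerated dual method of [2].

We ask for the best convergence time that holds uniformly over instances. A bound is *width-independent* if it depends at most polylogarithmically on the size and the coefficients of the instance. The notation $\tilde O$ hides such factors and powers of $\log(1/\epsilon)$.

### 1.1 Previous results

To our knowledge, the best width-independent bounds were as follows.

- **Fair allocation.** Diakonikolas, Fazel and Orecchia [3] obtained $\tilde O(\epsilon^{-2})$ rounds for fixed $\alpha\le1$ and $\tilde O(\epsilon^{-1})$ for fixed $\alpha>1$. Criado, Martínez-Rubio and Pokutta [4] obtained $\tilde O(\epsilon^{-1})$ for $\alpha=1$. The dual at $\alpha=1$ is the Kelly portfolio or Poisson likelihood problem, where the EM iteration takes $\tilde O(\epsilon^{-1})$ steps; see [5].
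- **Pure packing and covering LPs.** Diakonikolas and Kornowski [6] recently obtained $\tilde O(\epsilon^{-1})$ iterations and a nearly matching oracle lower bound.
- **Mixed packing–covering LPs.** Known bounds include $\tilde O(\epsilon^{-3})$ rounds [7] and $\tilde O(\mathrm{nnz}/\epsilon^2)$ sequential work [8]. The survey in [6] reports no depth better than $\epsilon^{-2}$. The $\tilde O(w/\epsilon)$ bound of [9] depends linearly on a width $w$.
- **Positive SDPs.** The algorithms of [10, 11] take $\tilde O(\epsilon^{-3})$ iterations.

### 1.2 New results

For a nonnegative vector $v$, let $|v|$ be the sum of its entries. Products, quotients, functions and inequalities of vectors are coordinatewise, and scalars stand for constant vectors. We work in exact real arithmetic, with $\exp$ and $\ln$ available.

**Network utility maximization.** Let $A\in\mathbb R_+^{m\times n}$ have no zero column. Its rows are links and its columns are flows. Consider
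$$\mathrm{OPT}=\max\Big\{U(x)=\sum_jU_j(x_j):\ Ax\le 1,\ x>0\Big\}.$$
Each $U_j'$ is a decreasing bijection of $(0,\infty)$, and its inverse $d_j$ is the *demand* of flow $j$. We assume that, for some $E\ge1$,
$$d_j\text{ is convex and }C^1,\qquad -q\,d_j'(q)\le E\,d_j(q)\quad(q>0).\tag{1}$$
The $\alpha$-fair utilities $w_jx^{1-\alpha}/(1-\alpha)$, read as $w_j\ln x$ at $\alpha=1$, have $d_j(q)=(w_j/q)^{1/\alpha}$. They satisfy (1) with $E=\max(1,1/\alpha)$. Different flows may have different exponents.

At link prices $\lambda$, the flows send $x(\lambda)_j=d_j((A^\top\lambda)_j)$. The dual function is
$$F(\lambda)=U(x(\lambda))+\langle\lambda,1-Ax(\lambda)\rangle\ \ge\ \mathrm{OPT}.$$
Since $U_j'(0+)=\infty$, the optimum $x^*$ is positive, and $x^*=x(\lambda^*)$ for a KKT multiplier $\lambda^*\ge0$. The natural scale of the problem is
$$W=|\lambda^*|=\sum_jx_j^*U_j'(x_j^*).$$
For $\alpha$-fair utilities, $W=\sum_jw_j$ if $\alpha=1$ and $W=(1-\alpha)\mathrm{OPT}$ otherwise. This is the scale used in [3]. Call $x$ an *$\epsilon$-solution* if $Ax\le1+\epsilon$ and $U(x)\ge\mathrm{OPT}-\epsilon W$.

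**Theorem 1.** *Assume (1). Let $\epsilon\in(0,1]$, let bounds $0<W_-\le W\le W_+$ be given, and put $L=2\ln\frac{6mW_+}{\epsilon W_-}$. In*
$$T=O\big(L\sqrt{E/\epsilon}+EL^2\big)$$
*rounds, iteration (2) below finds an $\epsilon$-solution $\bar x$ and prices $\lambda_T$ with $F(\lambda_T)\le\mathrm{OPT}+2\epsilon W$. In each round the flows best-respond to posted prices, and each link observes only its own load.*

For $\alpha=1$ we know $W$ exactly, so $L=O(\log(2m/\epsilon))$. For general $\alpha$, put $c_j=1/\max_iA_{ij}$ and $V=\sum_jw_jc_j^{1-\alpha}$. Since $c/n$ is feasible and $x^*\le c$, the scale $W$ lies between $V$ and $n^{\alpha-1}V$. Thus $L=O(\log(2m/\epsilon)+|1-\alpha|\log n)$, with no dependence on the entries of $A$ or the weights. If $\epsilon\le1/\alpha$, homogeneity shows that $\bar x/(1+\epsilon)$ is exactly feasible with utility $\mathrm{OPT}-O(\epsilon W)$.

**Corollary (Kelly portfolios and Poisson likelihood).** *Let $w>0$ and $|w|=1$. The function $f(\lambda)=-\sum_jw_j\ln(A^\top\lambda)_j$ can be minimized over the probability simplex to additive error $2\epsilon$ with $O(L/\sqrt\epsilon+L^2)$ gradient evaluations, where $L=2\ln(6m/\epsilon)$.*

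Indeed, here $W=1$, $F(\lambda)=|\lambda|+f(\lambda)+\text{const}$, $Ax(\lambda)=-\nabla f(\lambda)$, and $F(\lambda/|\lambda|)\le F(\lambda)$.

**Mixed packing–covering.** These programs include multipath routing with minimum-rate guarantees, and nonnegative linear systems.

**Theorem 2.** *Let $P\in\mathbb R_+^{m_1\times n}$, $C\in\mathbb R_+^{m_2\times n}$, $N=m_1+m_2+n$ and $\epsilon\in(0,1)$. A deterministic algorithm returns either*

- *$x\ge0$ with $Px\le1+\epsilon$ and $Cx\ge1-\epsilon$, or*
- *$Y,Z\ge0$ with $C^\top Z\le P^\top Y$ and $|Y|<|Z|$, which certifies that $\{x\ge0:Px\le1,\ Cx\ge1\}$ is empty.*

*It uses $O(\epsilon^{-1}\log^3(2N/\epsilon))$ rounds of matrix–vector products and coordinatewise operations. Hence it has depth $\tilde O(1/\epsilon)$ and work $\tilde O((N+\mathrm{nnz}(P)+\mathrm{nnz}(C))/\epsilon)$.*

This also improves the sequential bound of [8]. The only nonlocal operation is a stopping test that never fires on feasible instances.

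**Positive semidefinite programs.** For nonzero $d\times d$ matrices $A_1,\dots,A_n\succeq0$, write $\mathcal Ax=\sum_kx_kA_k$ and $(\mathcal A^*V)_k=\langle A_k,V\rangle$. The packing SDP is $\max\{|x|:x\ge0,\ \mathcal Ax\preceq I\}$. Its dual is $\min\{\operatorname{tr}V:V\succeq0,\ \mathcal A^*V\ge1\}$.

**Theorem 3.** *For $\epsilon\in(0,1/4]$, iteration (10) below finds feasible solutions of both programs, with values within a factor $1\pm O(\epsilon)$ of the optimum, in $O(\epsilon^{-1}\log^2(nd/\epsilon))$ iterations. Each iteration uses one application of $\mathcal A$, one of $\mathcal A^*$, and one eigendecomposition.*

Theorem 3 concerns the iteration count. We do not claim that the sketching used in [10, 11] to make iterations cheaper carries over.

**Lower bounds.** In the *local model*, variables and constraints are the nodes of a bipartite graph. Each node knows its own data and the global parameters. In each round, adjacent nodes exchange one arbitrary message in each direction.

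**Theorem 4.** *For $E\ge1$ and $\epsilon\le10^{-5}/E$, a local algorithm that finds $\epsilon$-solutions for $(1/E)$-fair utilities needs $\Omega(\sqrt{E/\epsilon})$ rounds. A local algorithm for feasible mixed packing–covering instances needs $\Omega(1/\epsilon)$ rounds as $\epsilon\to0$. Both bounds hold for randomized algorithms with success probability $2/3$.*

So, in this model and range, Theorems 1 and 2 are optimal up to logarithmic factors.

### 1.3 Ideas and credit

All three algorithms turn virtual queues into prices by exponentiation, as in multiplicative weights. They are analyzed by drift inequalities in the spirit of [1].

Iteration (2) is the accelerated entropic method of Auslender and Teboulle [12], with a floor on the prices. Its usual analysis needs a smoothness bound that is false here, and relative smoothness alone does not allow acceleration [13]. The new idea is a *speed limit*. Nonnegativity bounds the upward acceleration of each queue, and the drift inequality confines each queue to $[0,L]$. A queue therefore has no room to gain speed. Slow growth of the queues is in turn enough to prove the drift inequality.

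Theorem 3 uses the same kind of induction, applied to matrix multiplicative weights [14] with an optimistic step [15].

The energy in Theorem 2 contains the conjugate of the coupling term in the area-convex regularizer of [9], which builds on Sherman [16]. We remove the width with two repair procedures that enforce coordinatewise bounds at almost no cost in energy. Their monotone increments are in the style of Young [17].

Throughout, $\mathrm{KL}(a\|b)=a\ln(a/b)-a+b$ for $a,b>0$. Other notation is local to each section.

## 2. Proof of Theorem 1

### 2.1 The algorithm

Set $\delta=\epsilon W_-/(2m)$ and $R=W_+/\delta$, so that $R\ge2m/\epsilon$ and $L=2\ln(3R)$. Put
$$\gamma=\frac1{1000EL},\quad S_0=\frac1R,\quad\theta_t=\min\{\gamma,\sqrt{\gamma/S_t}\},\quad S_{t+1}=\frac{S_t}{1-\theta_t},\quad a_t=S_{t+1}-S_t=\theta_tS_{t+1}.$$
Start from $Q_0=0$ and $\lambda_0=W_+\mathbf 1$. With $z_t=\delta e^{Q_t}$, iterate
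$$\begin{aligned}\mu_t&=(1-\theta_t)\lambda_t+\theta_tz_t,&x_t&=x(\mu_t),\\ Q_{t+1}&=\max\{Q_t+a_t(Ax_t-1),0\},\qquad&\lambda_{t+1}&=(1-\theta_t)\lambda_t+\theta_tz_{t+1}.\end{aligned}\tag{2}$$
Stop at the first $T$ with $S_T-S_0\ge L/\epsilon$, and output $\bar x=\sum_{t<T}a_tx_t/(S_T-S_0)$. Note that $S_T\le2L/\epsilon$.

While $S_t\le1/\gamma$, each round multiplies $S_t$ by at least $e^\gamma$. Since $S_T/S_0=e^{O(L)}$, there are $O(L/\gamma)$ such rounds. Afterwards $S_{t+1}\ge S_t+\sqrt{\gamma S_t}$, so $\sqrt{S_t}$ grows by at least $\sqrt\gamma/3$ per round. This gives the stated bound on $T$.

We have $\theta_t\sqrt{1-\theta_t}\le\theta_{t+1}\le\theta_t$, and hence $a_{t+1}\le a_t/(1-\theta_t)$. With $\beta_t=\theta_t(1-\theta_{t-1})/\theta_{t-1}$ for $t\ge1$, it follows that
$$a_t\theta_t\le2\gamma,\qquad a_{t+1}\le(1+2\gamma)a_t,\qquad\beta_t\ge\tfrac12,\qquad\beta_ta_t\le a_{t-1}.\tag{3}$$
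By (1), $q^Ed_j(q)$ is nondecreasing. So for $\theta\le\gamma$,
$$q'\ge(1-\theta)q\ \Longrightarrow\ d_j(q')\le(1-\theta)^{-E}d_j(q)\le(1+2E\theta)\,d_j(q).\tag{4}$$

### 2.2 A one-sided substitute for smoothness

Let $\phi_j(q)=U_j(d_j(q))-q\,d_j(q)$. Then $\phi_j'=-d_j$ and $F(\lambda)=|\lambda|+\sum_j\phi_j((A^\top\lambda)_j)$. We drop the index $j$ in the next lemma. It needs no bound on $p/q$.

**Lemma 5.** *Let $0<\theta\le\gamma$ and $q,p,p'>0$ with $p'\le\frac32p$. Put $\hat q=(1-\theta)q+\theta p$ and $q'=(1-\theta)q+\theta p'$. Then*
$$\phi(q')-(1-\theta)\phi(q)-\theta\big[U(d(\hat q))-p'd(\hat q)\big]\le12E\theta^2d(q)\frac{(p'-p)^2}{p}.$$

*Proof.* Let $D(s)=\phi(s)-\phi(\hat q)-\phi'(\hat q)(s-\hat q)$. This is convex, nonnegative, and zero at $\hat q$. The bracket is the tangent to $\phi$ at $\hat q$, evaluated at $p'$. So the left side equals
$$\Delta=D(q')-(1-\theta)D(q).$$
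Put $q_-=(1-\theta)q$. Since $d$ is convex, $\phi''$ is nonincreasing. By (1) and (4), $\phi''\le M:=2Ed(q)/q$ on $[q_-,\infty)$.

*Case 1: $p\le4q$.* Here $\Delta\le D(q')\le\frac M2\theta^2(p'-p)^2\le4E\theta^2d(q)(p'-p)^2/p$.

*Case 2: $p>4q$ and $p'\ge p/2$.* Here $s:=|q'-\hat q|\le\theta p/2\le\frac23(\hat q-q)$. Since $\phi''$ is nonincreasing, $D(q')\le D(\hat q-s)$. By convexity, $D(\hat q-s)\le\frac23D(q)$. Hence $\Delta\le0$.

*Case 3: $p>4q$ and $p'<p/2$.* Here $q_-\le q'\le\hat q$, so $\Delta\le D(q_-)-D(q)+\theta D(q)$. We have
$$D(q_-)-D(q)\le\theta q\,|D'(q_-)|\le\theta q\cdot M\theta p,\qquad D(q)\le(\hat q-q)d(q)\le\theta p\,d(q).$$
Thus $\Delta\le3E\theta^2d(q)p$, and $p\le4(p'-p)^2/p$. ∎

### 2.3 The drift inequality

Define
$$\ell_t=Ax(\lambda_t),\qquad u_t=a_t(\ell_t-1),\qquad v_t=a_t(Ax_t-1),$$
$$\Psi_t=S_t\big(F(\lambda_t)-\mathrm{OPT}\big)+\sum_{s<t}a_s\big(\mathrm{OPT}-U(x_s)\big)+|z_t|.$$
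Here $v_t$ is the velocity of the queues, and $u_t$ is the velocity they would have at the prices $\lambda_t$.

Since $\lambda_0\ge\lambda^*$, we have $x(\lambda_0)\le x^*$. Hence $u_0\le0$ and $F(\lambda_0)\le\mathrm{OPT}+|\lambda_0|$, which gives $\Psi_0\le2m\delta$.

Suppose that $u_t\le\frac14$. Then $a_t\theta_t\ell_t=a_t\theta_t+\theta_tu_t\le3\gamma$. Both $\mu_t$ and $\lambda_{t+1}$ are at least $(1-\theta_t)\lambda_t$. So (3) and (4) give
$$v_t\le u_t+6E\gamma,\qquad u_{t+1}^+\le(1+2\gamma)(u_t^++6E\gamma)\le u_t^++7E\gamma,\tag{5}$$
where $u^+=\max(u,0)$.

**Lemma 6.** *If $u_t\le\frac14$, then $\Psi_{t+1}\le\Psi_t+m\delta a_t$.*

*Proof.* Write $z=z_t$ and $z'=z_{t+1}$. By (5), $v_t\le\ln\frac32$, so $z'\le\frac32z$. Apply Lemma 5 to each flow, with $q=A^\top\lambda_t$, $p=A^\top z$ and $p'=A^\top z'$. By Cauchy–Schwarz,
$$\frac{(p_j'-p_j)^2}{p_j}\le\sum_iA_{ij}\frac{(z_i'-z_i)^2}{z_i}.$$
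Summing over flows and multiplying by $S_{t+1}$ gives
$$S_{t+1}F(\lambda_{t+1})-S_tF(\lambda_t)-a_tU(x_t)+\langle z',v_t\rangle\le12E\sum_ia_t\theta_t\ell_{t,i}\frac{(z_i'-z_i)^2}{z_i}\le36E\gamma\sum_i\frac{(z_i'-z_i)^2}{z_i}.$$

Next, $Q_{t+1,i}-Q_{t,i}=v_{t,i}$ unless $Q_{t+1,i}=0$. In that case $z_i'=\delta$ and $Q_{t+1,i}-Q_{t,i}\le0\le v_{t,i}+a_t$. Also $\mathrm{KL}(a\|b)\ge(a-b)^2/(2\max(a,b))$. Therefore
$$|z'|-|z|=\langle z',Q_{t+1}-Q_t\rangle-\sum_i\mathrm{KL}(z_i'\|z_i)\le\langle z',v_t\rangle+m\delta a_t-\frac13\sum_i\frac{(z_i'-z_i)^2}{z_i}.$$
Add the two inequalities and use $36E\gamma\le\frac13$. ∎

For every $x>0$ we have $U(x)\le\mathrm{OPT}+\langle\lambda^*,Ax-1\rangle$. Since $\sum_{s<t}v_s\le Q_t$, it follows that
$$\sum_{s<t}a_s\big(U(x_s)-\mathrm{OPT}\big)\le W\|Q_t\|_\infty.\tag{6}$$

**Lemma 7.** *If $t\le T$ and $u_s\le\frac14$ for all $s<t$, then $\Psi_t\le m\delta(2+S_t-S_0)$ and $\|Q_t\|_\infty<L$.*

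*Proof.* The first claim follows from Lemma 6. Let $b=\|Q_t\|_\infty$. By (6) and weak duality, $\delta e^b\le\Psi_t+Wb$. Hence
$$e^b\le m(2+2L/\epsilon)+Rb\le R(1+L+b).$$
If $b\ge L$, then $e^b\le3Rb<3Re^{b/2}$. This gives $b<2\ln(3R)=L$, a contradiction. ∎

### 2.4 The speed limit

**Lemma 8.** *$u_t\le\frac14$ for all $t\le T$.*

*Proof.* We have $u_0\le0$. Suppose the claim holds up to time $t<T$ but fails at time $t+1$ on some link. We look only at that link.

Let $r=\lfloor1/(56E\gamma)\rfloor\ge16L$. By (5), each of the $r$ values preceding $u_{t+1}$ exceeds $\frac18$. Their indices are positive, because $u_0\le0$. Let $\tau\le t$ be the last index with $u_\tau\le0$.

For $s\ge1$, (2) gives $\mu_s=\lambda_s+\beta_s(\lambda_s-\lambda_{s-1})$. Convexity of the demands then gives $Ax_s\ge(1+\beta_s)\ell_s-\beta_s\ell_{s-1}$. By (3),
$$v_s\ge\tfrac32u_s-u_{s-1}^+\qquad(\tau<s\le t).$$
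Consequently
$$Q_{t+1}\ge\sum_{s=\tau+1}^tv_s\ge\frac12\sum_{s=\tau+1}^tu_s>\frac r{16}\ge L.$$
This contradicts Lemma 7 at time $t+1$, which needs only $u_0,\dots,u_t\le\frac14$. ∎

Lemma 7 now applies at time $T$. It gives
$$A\bar x-1\le\frac{Q_T}{S_T-S_0}\le\epsilon,\qquad\Psi_T\le2m\delta(S_T-S_0)\le\epsilon W(S_T-S_0).$$
The first and last terms of $\Psi_T$ are nonnegative, so concavity gives $U(\bar x)\ge\mathrm{OPT}-\epsilon W$. Finally, (6) gives $S_T(F(\lambda_T)-\mathrm{OPT})\le\Psi_T+WL\le2\epsilon WS_T$. This proves Theorem 1. ∎

## 3. Proof of Theorem 2

A variable whose column in $P$ is zero can be made large enough to satisfy every covering row in which it appears. Delete such variables and rows; a certificate for the remaining instance extends by zeros. If no variable remains, the problem is trivial. Otherwise rescale the variables so that each column of $P$ has maximum $1$. Set
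$$L=\lceil4\ln(60N/\epsilon)\rceil,\quad K=6L,\quad h=\tfrac1{20},\quad J=\lceil20L/\epsilon\rceil,\quad M=6NJ,\quad\delta=4e^{-L}.$$
Since $e^L\ge Le^{L/2}\ge24NM$, we have $\delta\le1/(6NM)$.

### 3.1 State and energy

The state consists of:

- prices $y\in\mathbb R_{>0}^{m_1}$ and $z\in\mathbb R_{>0}^{m_2}$, initially $1$;
- a vector $\xi\in\mathbb R^n$, initially $0$;
- nonnegative accumulators $X\in\mathbb R^n$, $Y\in\mathbb R^{m_1}$, $Z\in\mathbb R^{m_2}$ and $\tau\in\mathbb R$, initially $0$.

We always write $\omega=P^\top y$ and $x=\delta e^{\xi/\omega}$. Note that $|\omega|\le n|y|$. Every operation preserves
$$y\ge e^{(PX-\tau)/K},\qquad z=e^{(\tau-CX)/K},\qquad C^\top Z-P^\top Y\le\xi\le L\omega.\tag{7}$$
The last inequality says that $x\le4$. The energy is
$$H=K(|y|+|z|)+\langle\omega,x-\delta\rangle+|Y|-|Z|.$$
Let $g(s)=\mathrm{KL}(s\|\delta)\ge0$. For every $s>0$, direct substitution gives
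$$\omega_k(x_k-\delta)=s\xi_k-\omega_kg(s)+\omega_k\mathrm{KL}(s\|x_k).\tag{8}$$
In particular, $\omega_k(x_k-\delta)=\max_s\{s\xi_k-\omega_kg(s)\}$. So increasing $y$ with $\xi$ fixed cannot increase $\langle\omega,x-\delta\rangle$.

The algorithm runs $J$ phases and then outputs $X/\tau$. Each phase is as follows.

1. If $|y|+|z|>M$, stop and output $(Y+Ly,\,Z)$.
2. Replace $y$ by $\max(y,1)$ and perform a *price repair*.
3. Repeat $K$ times: perform a *load repair*, then a *step*.

We will verify inductively that, from the end of item 2 to the end of the phase,
$$|y|+|z|\le3M,\qquad C^\top z\le5\omega.\tag{9}$$

### 3.2 The repairs

**Lemma 9.** *If $0\le s_0\le\dots\le s_r$ and $s_{t+1}\le2s_t$, then $\sum_{t<r}e^{-s_t}(s_{t+1}-s_t)\le2(1-e^{-s_r})$.*

*Proof.* For $s\in[s_t,s_{t+1}]$ we have $e^{-s_t}\le e^{-s/2}$. So the sum is at most $\int_0^{s_r}e^{-s/2}ds\le2(1-e^{-s_r})$. ∎

**Price repair.** Write $y(u)=ye^{Pu}$ and $z(u)=ze^{-Cu}$. Start at $u^0=\delta\mathbf1$. In each round, multiply $u_k$ by $1+1/L$ for every $k$ with $(C^\top z(u))_k>4(P^\top y(u))_k$. When there is no such $k$, replace $(y,z,X)$ by $(y(u),z(u),X+Ku)$.

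**Lemma 10.** *The price repair takes $O(L^2)$ rounds, increases $|y|+|z|$ by at most $1$, and ends with $C^\top z\le4\omega$.*

*Proof.* On entry, $y\ge1$ and $|y|+|z|+1\le M+m_1+1\le2M$. We show by induction that
$$|y(u^t)|+|z(u^t)|\le|y|+|z|+1.$$
Initially $|y(u^0)|-|y|\le2n\delta|y|\le1$.

If the bound holds at round $t$, then $e^{Pu^t}\le2M\le e^L$. So $\Delta=u^{t+1}-u^t$ satisfies $P\Delta\le1$. By the rule for choosing coordinates,
$$|y(u^{t+1})|-|y(u^t)|\le2\langle P^\top y(u^t),\Delta\rangle\le\tfrac12\langle z(u^t),C\Delta\rangle.$$
Sum over the rounds so far, and apply Lemma 9 to each sequence $(Cu^t)_j$. This gives $|y(u^{t+1})|-|y(u^0)|\le|z|-|z(u^{t+1})|$, which completes the induction.

As $u$ increases, $C^\top z(u)$ decreases and $P^\top y(u)$ increases. A coordinate chosen in some round was therefore chosen in all earlier rounds. Since $u_k\le\max_i(Pu)_i\le L$, there are $O(L\ln(L/\delta))=O(L^2)$ rounds. ∎

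Thus item 2 increases $H$ by at most $K(m_1+1)$.

**Load repair.** Write $x(v)=xe^{-P^\top v/\omega}$. Start at $v^0=\delta\mathbf1$. In each round, double $v_i$ for every $i$ with $(Px(v))_i>2$. When there is no such $i$, replace $Y$ by $Y+v$ and $\xi$ by $\max(\xi-P^\top v,0)$.

**Lemma 11.** *Under (9), the load repair takes $O(L)$ rounds, increases $H$ by at most $1$, and ends with $\delta\le x\le2$ and $Px\le3$.*

*Proof.* Put $s^t=P^\top v^t/\omega$. By the doubling rule,
$$2|v^{t+1}-v^t|\le\langle v^{t+1}-v^t,Px(v^t)\rangle=\sum_k\omega_kx_ke^{-s_k^t}(s_k^{t+1}-s_k^t).$$
By Lemma 9, at every round,
$$|v|\le m_1\delta+\langle\omega,x-x(v)\rangle\le1+12nM.$$
The loads only decrease, so a row doubled in some round was doubled in all earlier rounds. Hence there are $O(L)$ rounds.

The new $x$ is $\max(x(v),\delta)$. It satisfies the stated bounds because $Px(v)\le2$ and $n\delta\le1$. The change in $H$ is at most
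$$|v|-\langle\omega,x-x(v)\rangle+\delta|\omega|\le\delta(m_1+3nM)\le1.\qquad∎$$

### 3.3 The step

For $\tilde x$ in the box $B=\{x/2\le\tilde x\le2x\}$, define
$$\rho=\frac hK(P\tilde x-1),\qquad y'=ye^\rho,\qquad z'=ze^{h(1-C\tilde x)/K},\qquad\omega'=P^\top y',$$
$$\bar y=y\int_0^1e^{s\rho}ds,\qquad\tilde y=\bar y\Big(1-\frac{Pg(\tilde x)}K\Big),\qquad\xi'=\xi+h(C^\top z'-P^\top\tilde y),\qquad G(\tilde x)=\delta e^{\xi'/\omega'}.$$

**Lemma 12.** *After a load repair and under (9), we have $\tilde y\ge0$ on $B$. Moreover, $G$ maps $B$ into itself and is $\frac12$-Lipschitz in the metric $\|\ln a-\ln b\|_\infty$.*

*Proof.* On $B$ we have $P\tilde x\le6$ and $\delta/2\le\tilde x\le4$. Hence $|\ln(\tilde x/\delta)|\le L$, $0\le g(\tilde x)\le L\tilde x$ and $-h/K\le\rho\le5h/K$. It follows that
$$0\le\tilde y\le\bar y\le2y',\qquad C^\top z'\le e^{h/K}C^\top z\le6\omega'.$$
Since $0\le\xi/\omega\le L$, each coordinate satisfies
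$$\Big|\frac{\xi_k'}{\omega_k'}-\frac{\xi_k}{\omega_k}\Big|\le L\Big|\frac{\omega_k}{\omega_k'}-1\Big|+6h\le7h<\ln2.$$
Thus $G(\tilde x)\in B$. In particular, $|\xi_k'/\omega_k'|\le L$.

Let $\partial$ denote the derivative along any direction with $\|\partial\ln\tilde x\|_\infty\le1$. Then $|\partial\rho_i|\le6h/K=h/L$. So $|\partial\ln\omega_k'|$ and $|\partial\ln\bar y_i|$ are at most $h/L$. Also $|\partial(Pg(\tilde x))_i|\le6L=K$. Therefore $|\partial\tilde y_i|\le2\bar y_i\le4y_i'$.

With $s=h(C\tilde x)_j/K$, we have
$$|\partial z_j'|\le z_je^{h/K}se^{-s}\le\tfrac12z_je^{h/K},$$
however large $s$ is. Hence $|\partial(C^\top z')_k|\le3\omega_k'$. Altogether,
$$|\partial(\xi_k'/\omega_k')|\le h(3+4)+L\cdot h/L=8h\le\tfrac12.$$
The box is convex in logarithmic coordinates, so the Lipschitz bound follows. ∎

A **step** computes $\tilde x$ by applying $G$ to $x$ a total of $L$ times. Using the quantities defined by this $\tilde x$, it then sets
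$$(y,z,\xi)\leftarrow(y',z',\xi'),\qquad(X,Y,Z,\tau)\leftarrow(X,Y,Z,\tau)+h(\tilde x,\tilde y,z',1).$$
The new $x$ is $G(\tilde x)\le4$, so (7) is preserved.

Over the $K$ steps of a phase, $|y|+|z|$ grows by a factor of at most $e^{5h}<\frac32$. Each ratio $(C^\top z)_k/\omega_k$ grows by a factor of at most $e^{2h}<\frac54$. With Lemma 10, this maintains (9).

**Lemma 13.** *A step increases $H$ by at most $1$.*

*Proof.* Apply (8) with $s=\tilde x_k$ before and after the step. The term $\langle\omega,x-\delta\rangle$ increases by at most
$$\langle\tilde x,\xi'-\xi\rangle-\langle Pg(\tilde x),y'-y\rangle+\mathcal E,\qquad\mathcal E=\sum_k\omega_k'\,\mathrm{KL}(\tilde x_k\|G(\tilde x)_k).$$
Since $y'-y=\bar y\rho$, we have $\langle K-Pg(\tilde x),y'-y\rangle=h\langle\tilde y,P\tilde x-1\rangle$. Convexity of the exponential gives $K(|z'|-|z|)\le h\langle z',1-C\tilde x\rangle$. So $H$ increases by at most
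$$h\Big[\langle\tilde x,C^\top z'-P^\top\tilde y\rangle+\langle\tilde y,P\tilde x-1\rangle+\langle z',1-C\tilde x\rangle+|\tilde y|-|z'|\Big]+\mathcal E=\mathcal E.$$
By Lemma 12, $\|\ln G(\tilde x)-\ln\tilde x\|_\infty\le2^{-L}$. Since $\mathrm{KL}(a\|ae^s)\le as^2$ for $|s|\le1$,
$$\mathcal E\le4^{-L}\langle y',P\tilde x\rangle\le18M\,4^{-L}\le1.\qquad∎$$

### 3.4 Conclusion

Initially $H\le KN$. Each phase adds at most $K(m_1+3)\le2KN$. So $H\le3KNJ=KM/2$ throughout.

Suppose the algorithm stops in item 1. By (7), $C^\top Z\le P^\top(Y+Ly)$. Since $\langle\omega,x-\delta\rangle\ge-\delta|\omega|\ge-|y|$,
$$|Y+Ly|-|Z|\le H-(K-L-1)(|y|+|z|)<\frac{KM}2-\frac K2M=0.$$
So the output is a certificate of the stated form.

Otherwise the algorithm ends with $\tau=JKh\ge KL/\epsilon$ and $y,z\le3M\le e^L$. By (7), $PX\le\tau+KL$ and $CX\ge\tau-KL$. So $X/\tau$ is the required solution.

Each phase takes $O(L^2)+K\cdot O(L)$ rounds, for a total of $O(L^3/\epsilon)$. ∎

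## 4. Proof of Theorem 3

Scale all the matrices by a common factor so that $\min_k\|A_k\|=1$ in operator norm. The packing optimum then satisfies $\mathrm{OPT}\ge1$. Set
$$L=\lceil4\ln(9nd/\epsilon)\rceil,\quad\eta=\frac1{24L},\quad h=\frac1{12},\quad\delta=\frac\epsilon d,\quad T=\lceil24L^2/\epsilon\rceil.$$
Start from $x_{0,k}=1/(n\|A_k\|)$ and $Q_0=0$. Write $V_t=\delta e^{Q_t}$, and let $[\cdot]_+$ replace negative eigenvalues by zero. Iterate
$$\tilde x_t=x_te^{\eta(1-\mathcal A^*V_t)},\qquad Q_{t+1}=\big[Q_t+h(\mathcal A\tilde x_t-I)\big]_+,\qquad x_{t+1}=x_te^{\eta(1-\mathcal A^*V_{t+1})}.\tag{10}$$
Define
$$H_t=\frac{|x_t|}\eta+\frac{\operatorname{tr}V_t}h+\sum_{s<t}\big(\operatorname{tr}V_{s+1}-|\tilde x_s|\big).$$
Then $H_0\le24L+12\epsilon\le\epsilon T$.

**Lemma 14.** *If $\mathcal Ax_t\preceq4I$, then $H_{t+1}\le H_t+\epsilon$.*

*Proof.* Drop the index $t$, use primes for time $t+1$, and put $D=V'^{1/2}-V^{1/2}$. Let $(\sigma_i,e_i)$ and $(\nu_j,f_j)$ be orthonormal eigensystems of $V'$ and $V$. Since $\mathrm{KL}(\sigma\|\nu)\ge(\sqrt\sigma-\sqrt\nu)^2$,
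$$\langle V',Q'-Q\rangle-\operatorname{tr}V'+\operatorname{tr}V=\sum_{i,j}\langle e_i,f_j\rangle^2\,\mathrm{KL}(\sigma_i\|\nu_j)\ge\|D\|_F^2.$$
Write $Q'=Q+h(\mathcal A\tilde x-I)+\Gamma$, where $0\preceq\Gamma\preceq hI$ and $\Gamma Q'=0$. Then $\langle V',\Gamma\rangle=\delta\operatorname{tr}\Gamma\le h\epsilon$. Consequently
$$H'-H\le\epsilon-12\|D\|_F^2+\frac1\eta\sum_kx_k\Big[e^{\eta-b_k}-1-(\eta-b_k)e^{\eta-a_k}\Big],\tag{11}$$
where $a=\eta\mathcal A^*V$ and $b=\eta\mathcal A^*V'$.

For real $r,s$ we have $e^s-e^r\le(s-r)e^s$ and $e^r-1\le re^r$. Adding these gives $e^s-1-se^r\le(s-r)(e^s-e^r)$. So each bracket in (11) is at most $e^\eta(b_k-a_k)(e^{-a_k}-e^{-b_k})$, which is symmetric in $a_k$ and $b_k$. For scalars $0\le a<b$,
$$\frac{(b-a)(e^{-a}-e^{-b})}{(\sqrt b-\sqrt a)^2}\le2\big((b-a)+2a\big)\frac{e^{-a}-e^{-b}}{b-a}\le2(1+2a)e^{-a}\le4e^{-1/2}.$$
Each bracket is therefore at most $3(\sqrt{b_k}-\sqrt{a_k})^2$.

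Now $\sqrt{\langle A_k,V\rangle}=\|A_k^{1/2}V^{1/2}\|_F$. By the triangle inequality, the last term of (11) is at most
$$3\sum_kx_k\|A_k^{1/2}D\|_F^2=3\langle\mathcal Ax,D^2\rangle\le12\|D\|_F^2.\qquad∎$$

**Lemma 15.** *For all $t\le T$, $\mathcal Ax_t\preceq4I$ and $\|Q_t\|<L$.*

*Proof.* Both claims hold at time $0$, where $\mathcal Ax_0\preceq I$. Suppose they hold up to time $t<T$.

By Lemma 14, $H_{t+1}\le2\epsilon T$. For $s\le t$ we have $x_s\le4$, so $|\tilde x_s|\le5n$. Hence $\operatorname{tr}V_{t+1}\le h(2\epsilon T+5nT)\le nT$, and
$$e^{\|Q_{t+1}\|}\le ndT/\epsilon\le25ndL^2/\epsilon^2<e^L.$$
The last inequality uses $e^{L/2}\ge81nd/\epsilon^2$ and $e^{L/2}\ge L^2/3$.

Fix a unit vector $w$, put $\ell_s=w^\top(\mathcal Ax_s)w$, and suppose that $\ell_{t+1}>4$. Let $r=12L=1/(2\eta)$. Since $\ell_{s+1}\le e^\eta\ell_s$, each of the $r$ values preceding $\ell_{t+1}$ exceeds $4e^{-1/2}>2.4$. Their indices are positive, because $\ell_0\le1$.

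For $s\ge1$ we have $\tilde x_s=x_s^2/x_{s-1}\ge2x_s-x_{s-1}$. Therefore
$$w^\top Q_{t+1}w\ge h\sum_{s=t+1-r}^t(2\ell_s-\ell_{s-1}-1)\ge h(1.4r+\ell_t-\ell_{t-r})\ge h(1.4r-4)\ge hr=L.$$
This contradicts $\|Q_{t+1}\|<L$. ∎

Let $\bar x=\frac1T\sum_{t<T}\tilde x_t$ and $\bar V=\frac1T\sum_{t=1}^TV_t$. By Lemma 15,
$$hT(\mathcal A\bar x-I)\preceq Q_T\preceq LI,\qquad\eta T(1-\mathcal A^*\bar V)=\ln(x_T/x_0)\le\ln(4n)\le L.$$
So $\bar x/(1+\epsilon)$ and $\bar V/(1-\epsilon)$ are feasible. Moreover,
$$\operatorname{tr}\bar V-|\bar x|\le H_T/T\le2\epsilon\le2\epsilon\,\mathrm{OPT}.$$
Weak duality now gives $|\bar x|\ge(1-3\epsilon)\mathrm{OPT}$ and $\operatorname{tr}\bar V\le(1+3\epsilon)\mathrm{OPT}$. ∎

## 5. Proof of Theorem 4

Each bound uses two instances with the same global parameters. A randomized algorithm with success probability $2/3$ succeeds on both for some common choice of random bits. So we may assume that the algorithm is deterministic.

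**Fair allocation.** Let $\alpha=1/E$, $k=\lfloor\sqrt{E/\epsilon}/60\rfloor\ge4E$ and $n=2k+1$. Take unit weights, and links $x_j+x_{j+1}\le1$ for $1\le j<n$. Put $\varrho=(1+1/k)^E\in[1+E/k,\,3]$.

The optimum gives rate $\varrho/(1+\varrho)$ to the odd flows and $1/(1+\varrho)$ to the even flows. To check this, note that every link is tight and the two marginal utilities are $kc$ and $(k+1)c$ for some $c>0$. The prices $\lambda^*_{2i}=ic$ and $\lambda^*_{2i+1}=(k-i)c$ then satisfy the KKT conditions. The two rates differ by at least $E/(4k)$, and $W\le n\le3k$.

An $\epsilon$-solution $x$ satisfies $x\le2$, and $U$ is $(\alpha/4)$-strongly concave on that region. Hence
$$\mathrm{OPT}-2\epsilon W\le U(x)-\langle\lambda^*,Ax-1\rangle\le\mathrm{OPT}-\frac\alpha8\|x-x^*\|_2^2,$$
so $\|x-x^*\|_2^2\le48E\epsilon k$.

Now consider the same path on the flows labelled $2,\dots,n+1$. This exchanges the two optimal rates on the common labels. After $T\le k/4$ rounds, at least $n-2T-3\ge k$ flows have seen the same information in both instances, so they output the same rates. The triangle inequality gives
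$$k\Big(\frac E{4k}\Big)^2\le4\cdot48E\epsilon k,\qquad\text{that is,}\qquad k^2\ge\frac E{3072\,\epsilon}.$$
This contradicts $k^2\le E/(3600\epsilon)$.

**Mixed packing–covering.** Let $\epsilon<1/8$ and $i=\lfloor1/(8\epsilon)\rfloor$. On $2i+2$ variables, impose $x_j+x_{j+1}=1$ as pairs of inequalities. Add $x_1\ge1$ in one instance and $x_2\ge1$ in the other. Both instances are feasible.

Any approximate solution has $x_{j+2}\ge x_j-2\epsilon$. So $x_{2i+1}\ge\frac34-\epsilon$ in the first instance, and $x_{2i+1}\le\frac14+2\epsilon$ in the second. This variable must therefore distinguish the instances, which takes $\Omega(i)$ rounds. ∎
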